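\documentclass{amsart}

\usepackage[a4paper,hmargin=2.8cm,vmargin=3.5cm]{geometry}
\usepackage{amsfonts,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\var}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\ptl}{\partial}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\pp}{\mathcal{P}}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The convex body isoperimetric conjecture in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
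We prove the convex body isoperimetric conjecture in dimension two: among planar convex domains of given area, the disk requires the longest fence to cut off any prescribed fraction of the area. It is the only maximizer, for every fraction. For the fraction $1/2$ this is P\'olya's problem, solved by Esposito, Ferone, Kawohl, Nitsch and Trombetti. The proof combines a comparison of the isoperimetric profile with cones whose vertex lies outside the domain, valid in every dimension and for every anisotropy, with integral formulas for the chords that cut off a fixed area.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{partitioning problem} in a domain $\Om$ asks for the least boundary area needed to separate a region of prescribed volume from the rest of $\Om$, when the part of the boundary lying on $\ptl\Om$ is not counted. This least area, as a function of the volume, is the \emph{isoperimetric profile} $I_\Om$. It can be computed for very few domains, so that sharp comparisons with model domains are a central part of the theory.

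For a bounded convex domain, the general upper bound available so far is $I_\Om\leq I_\cc$, where $\cc$ is a convex cone containing $\Om$ with vertex on $\ptl\Om$. It was obtained by Kuwert~\cite{kuwert} for smooth domains, by Ritor\'e and Vernadakis~\cite{rv} without regularity assumptions, and by Rosales~\cite[Thm.~5.11]{rosales} for anisotropic perimeters. This bound ignores the volume of $\Om$, and it is never attained when $\Om$ is strictly convex. The optimal bound is predicted by the \emph{convex body isoperimetric conjecture}, which goes back to Wichiramala, see Morgan~\cite{morgan}: \emph{among convex domains of given volume, the ball has the largest profile at every volume}.

In the plane, and for one half of the area, this is the problem of the longest shortest fence, raised by P\'olya~\cite{polya} in 1958. It was solved by Esposito, Ferone, Kawohl, Nitsch and Trombetti~\cite{efknt}. The problem is delicate because straight fences do not suffice: all the bisecting chords of the Auerbach triangle are longer than the diameter of the disk with the same area, see \cite{efknt} and Fusco and Pratelli~\cite{fp}. For the other fractions, the results known to us concern particular domains or small areas. Berry et al.~\cite{berry} studied regular polygons and small areas. Wang and Wang~\cite{ww} treated perturbations of the disk, and domains with two axes of symmetry and exactly four vertices.

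In this article we settle the planar conjecture. In Theorem~\ref{th:main} we show that, if $\Om\subset\rr^2$ is a bounded convex domain and $D$ is a disk with the same area, then
\[
I_\Om(v)\leq I_D(v)\quad\text{for every } v\in(0,|\Om|),
\]
and that equality for a single $v$ forces $\Om$ to be a disk. No regularity or symmetry is assumed. The theorem of \cite{efknt} is not used, and we get a short new proof of it, see Remark~\ref{re:polya}. We do not prove the conjecture in dimensions larger than two.

The starting point is Theorem~\ref{th:cone}, where we adapt the argument of \cite[Prop.~5.10]{rosales} to cones with vertex \emph{outside} the domain. Unlike the previous comparison, this one is sharp for the disk at every area up to one half. Suppose now that $I_\Om(v)\geq I_D(v)$, and consider all the chords of $\Om$ which cut off the same area as the chord of an optimal arc in $D$. The cone comparison shows that these chords are at least as long as in the disk. It also gives a quadratic gain, measured by the oscillation of the curvature radius of their envelope. On the other hand, two integral formulas show that the excess of length is paid for by the oscillation of the envelope itself. These two facts are incompatible at high frequencies, by Wirtinger's inequality. The low frequencies are removed by means of the moments of the caps.

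Some of our tools are classical: the theorems of Dupin on the curves of flotation and of buoyancy, Blaschke's rolling theorem, and Hurwitz's use of Fourier series. An area formula for a family of bisecting arcs already plays an important role in \cite{efknt}. The last step requires comparing explicit constants. This is done in two small tables, whose entries are values of elementary functions.

The paper has four more sections and an appendix. Section~\ref{sec:prelimi} contains facts about convex caps and chords. In Section~\ref{sec:part} we prove the cone comparison and apply it to the chords. The integral formulas are derived in Section~\ref{sec:formulas}, and the main theorem is proved in Section~\ref{sec:main}. The appendix gives two bounds for the centroid of a circular segment.

\section{Preliminaries}
\label{sec:prelimi}

We identify $\rr^2$ with $\mathbb{C}$ and write $|E|$ for the Lebesgue measure of a set $E$. For a $2\pi$-periodic function $f$ we denote by $\av{f}$ its mean value and by $f_k:=\av{fe^{-ik\var}}$ its Fourier coefficients. When $f$ is real we have $|f_k|\leq(\sup f-\inf f)/\pi$ for $k\neq0$. All decimal bounds are rounded in the safe direction.

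\subsection{Some facts about convexity}

\begin{lemma}
\label{lem:cap}
Let $A$ be a planar convex body of area $a$ which meets a supporting line in a segment of length $2\tau$. Let $\ell$ be the height of $A$ over this line, and $e$ the height of its centroid. Then
\[
\ell\leq\frac{a}{\tau},\qquad e\leq\frac{a}{3\tau},\qquad \ell-e\leq\frac{2a}{3\tau}.
\]
\end{lemma}

\begin{proof}
The first inequality holds because $A$ contains a triangle of base $2\tau$ and height $\ell$. The length of the section of $A$ at height $y$ is concave on $[0,\ell]$. Subtract from it the same function for a triangle with base $2\tau$ and area $a$. The difference has zero integral and is first nonnegative and then nonpositive, so that $e\leq a/(3\tau)$. For a triangle with height $\ell$ and area $a$ the signs appear in the opposite order, so that $e\geq\ell/3$.
\end{proof}

If $g$ is a periodic $C^{1,1}$ function with $g_{\pm1}=0$, then comparing Fourier coefficients gives
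\[
g(\var)=\frac1{2\pi}\int_0^{2\pi}(g+g'')(\var+\sigma)\,(\pi-\sigma)\sin\sigma\,d\sigma .
\]
The kernel $(\pi-\sigma)\sin\sigma$ takes values in $[0,1.82]$. Hence
\begin{equation}
\label{eq:kernel}
g_{\pm1}=0\ \text{ and }\ g+g''\geq0\quad\Longrightarrow\quad 0\leq g\leq1.82\,\av{g}.
\end{equation}

\subsection{Constants attached to the disk}

Fix $\theta\in(0,\pi/2]$ and set
\[
s:=\sin\theta,\quad c:=\cos\theta,\quad q:=1-c,\quad b:=\frac\pi2-\theta,\quad a:=\theta-sc,\quad r:=\frac{2s^3}{3a},\quad e_*:=\frac a{3s}=\frac{2s^2}{9r}.
\]
In the unit disk, a chord of length $2s$ lies at distance $c$ from the center and cuts off a segment of area $a\leq\pi/2$. The centroid of this segment is at distance $r$ from the center. For $\theta=\pi/2$ we interpret $c/b$ as $1$. In Appendix~\ref{app:r} we check that
\begin{equation}
\label{eq:r}
r_-:=1-\frac{3q}5+\frac{q^2}{60}\leq r\leq r_+:=1-\frac{3q}5+\frac{q^2}{40}.
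\end{equation}
Put $\eps:=c-r_-+2s^2/(9r_-)$. Then
\begin{equation}
\label{eq:eps}
r-e_*\geq c-\eps,\qquad e_*\leq\frac{2q}5+\frac{q^2}{60}+\eps .
\end{equation}
The function $\eps/q=2(2-q)/(9r_-)-2/5-q/60$ is increasing in $q$, since the derivative of $(2-q)/r_-$ is $(1/5-q/15+q^2/60)/r_-^2\geq0.15$. By evaluating it we get
\begin{equation}
\label{eq:epsval}
\begin{gathered}
\eps\leq0.0475\,q\ \text{ if } q\leq0.1,\qquad \eps\leq0.072\,q\ \text{ if } q\leq0.6,\\
\eps\leq0.0557\ \text{ if } q\leq0.7,\qquad \eps\leq0.0714\ \text{ if } q\leq0.8,\qquad \eps\leq0.1167\ \text{ if } q\leq1.
\end{gathered}
\end{equation}

\subsection{Chords cutting off a fixed area}

Let $\Om\subset\rr^2$ be a bounded convex domain with $|\Om|=\pi$. For every $\var$ there is a unique number $h(\var)$ such that the \emph{cap}
\[
\Om_\var:=\{x\in\Om\,;\,\operatorname{Re}(xe^{-i\var})>h(\var)\}
\]
has area $a$. We denote by $2\tau(\var)$ the length of the corresponding chord.

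The endpoints of a chord are locally Lipschitz functions of its line, as long as the line meets $\Om$. By differentiating the area of the cap we see that $h$ is $C^1$ and that the midpoint of the chord is $e^{i\var}Z$, where
\[
Z:=h+ih'.
\]
Thus $h'$ and $\tau$ are Lipschitz. We set $\rho:=h+h''$, which is the signed curvature radius of the envelope of the chords. The endpoints $x_\pm=e^{i\var}(Z\pm i\tau)$ run once around $\ptl\Om$, and almost everywhere
\begin{equation}
\label{eq:ends}
x_\pm'=e^{i\var}\big(\mp\tau+i(\rho\pm\tau')\big).
\end{equation}
By computing the area enclosed by $x_+$ we obtain
\begin{equation}
\label{eq:area}
1=\av{h\rho+\tau^2}=\av{h^2-h'^2+\tau^2}.
\end{equation}
The normal velocity of the chord at the point $e^{i\var}(Z+it)$ is $t$. Hence, if $f$ is continuous or is the characteristic function of a half-plane, then $\int_{\Om_\var}f$ is Lipschitz in $\var$ and
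\begin{equation}
\label{eq:flux}
\frac{d}{d\var}\int_{\Om_\var}f=\int_{-\tau}^{\tau}t\,f\big(e^{i\var}(Z+it)\big)\,dt\quad\text{almost everywhere.}
\end{equation}

A change of origin only modifies the coefficients $h_{\pm1}$. We call $o$ the origin for which $h_{\pm1}=0$. With $\la:=\tau/s$, we define
\[
U:=\av{\la^2-1},\qquad W:=\av{\la^3-1},\qquad V:=\av{(\rho-c)^2},\qquad Y:=2\sum_{k\geq2}k^2|h_k|^2 .
\]
These numbers do not depend on the origin, and they vanish for the disk. We have $Y\leq\av{h'^2}$, with equality when the origin is $o$. Since $\rho_k=(1-k^2)h_k$, for every $\kappa>0$ we get
\begin{equation}
\label{eq:wirt}
Y\leq\kappa V+2\sum_{k\geq2}\big(k^2-\kappa(k^2-1)^2\big)_+\,|h_k|^2 .
\end{equation}

\section{The partitioning problem in convex domains}
\label{sec:part}

Let $K\subset\rr^{n+1}$ be a convex body with $0$ in its interior, and $h_K$ its support function. The anisotropic perimeter of a set $E$ in a domain $\Om$ is $\pp_K(E,\Om)=\int_{\ptl^*E\cap\Om}h_K(N_E)\,dA$, and the associated profile is
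\[
I_{\Om,K}(v):=\inf\{\pp_K(E,\Om)\,;\,E\subset\Om,\ |E|=v\}.
\]
When $K$ is the unit ball we write $I_\Om$. In this case $I_\Om(v)=I_\Om(|\Om|-v)$.

\begin{theorem}
\label{th:cone}
Let $\Om\subset\rr^{n+1}$ be a bounded convex domain and $p\notin\Om$. Denote by $\cc$ the cone $\{t(x-p)\,;\,x\in\Om,\ t>0\}$, and by $S$ the volume of $\operatorname{conv}(\Om\cup\{p\})\setminus\Om$. Then, for any $v\in(0,|\Om|)$,
\[
I_{\Om,K}(v)\leq(n+1)\,|K\cap\cc|^{1/(n+1)}\,(v+S)^{n/(n+1)}.
\]
\end{theorem}

\begin{proof}
Choose $t>0$ such that $E:=(p+tK)\cap\Om$ has volume $v$. Let $\cc'\subseteq\cc$ be the cone with vertex $0$ over $\ptl(tK)\cap(\Om-p)$. On $\ptl K$ the function $h_K(N)$ is the normal component of the position vector, and so $\pp_K(E,\Om)=(n+1)\,t^n|K\cap\cc'|$. The set $p+(tK\cap\cc')$ lies in $p+tK$ and in $\operatorname{conv}(\Om\cup\{p\})$. Therefore $t^{n+1}|K\cap\cc'|\leq v+S$, and the claim follows.
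\end{proof}

For $p\in\ptl\Om$ we have $S=0$, and we recover the inequality in \cite[Thm.~5.11]{rosales}. In the Euclidean plane the theorem reads
\begin{equation}
\label{eq:cone}
I_\Om(v)^2\leq2\alpha\,(v+S),
\end{equation}
where $\alpha$ is the angle under which $\Om$ is seen from $p$.

It is classical that the minimizers in the unit disk $D$ are bounded by diameters or by circular arcs orthogonal to $\ptl D$, see \cite{bs}. The arc whose chord has length $2s$ cuts off the area $v_\theta$ and has length $P_\theta=I_D(v_\theta)$, where
\[
v_\theta=a+\frac{s^2}{c^2}\,(b-sc),\qquad P_\theta=\frac{2bs}{c}.
\]
For $\theta=\pi/2$ these values are $\pi/2$ and $2$. Every area in $(0,\pi/2]$ equals $v_\theta$ for some $\theta$. From now until the end of Section~\ref{sec:formulas} we assume that $\Om\subset\rr^2$ is a bounded convex domain with
\begin{equation}
\label{eq:H}
|\Om|=\pi\qquad\text{and}\qquad I_\Om(v_\theta)\geq P_\theta .
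\end{equation}

\begin{proposition}
\label{prop:gain}
Define $\eta\in(-\pi/2,\pi/2)$ by $\rho=\tau\tan\eta$. Then $\la\geq1$ and, almost everywhere,
\begin{equation}
\label{eq:gain}
-\frac{\tau^3}{\pi-a}\leq\rho\leq\frac{\tau^3}a,\qquad\qquad\Big(\frac\rho\la-c\Big)^2\leq\frac{3c}{b}\;\frac{\la^2-1}{\cos\eta}.
\end{equation}
\end{proposition}

\begin{proof}
Take $\var$ for which \eqref{eq:ends} holds. The lines through $x_\pm$ with directions $x_\pm'$ support $\Om$. They make signed angles $\gamma_\pm$ with the normal of the chord, where $\tan\gamma_\pm=(\rho\pm\tau')/\tau$. If $\rho\neq0$, they form with the chord a triangle of area $\tau^3/|\rho|=\tau^2|\cot\eta|$. This triangle contains $\Om_\var$ when $\rho>0$, and $\Om\setminus\Om_\var$ when $\rho<0$. This proves the bounds for $\rho$. The angle at its apex is $\alpha=|\gamma_++\gamma_-|$, and
\[
|\tan\eta|=\frac{\sin\alpha}{\cos\alpha+\cos(\gamma_+-\gamma_-)}\geq\tan\frac\alpha2 .
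\]
Thus $\alpha\leq2|\eta|$. We apply \eqref{eq:cone} at the apex, with area $v_\theta$ if $\rho>0$ and with area $\pi-v_\theta$ if $\rho<0$. In both cases we get
\[
P_\theta^2\leq4\eta\,(\tau^2\cot\eta+v_\theta-a).
\]
If $\rho=0$ the two lines are parallel, and a cut orthogonal to them gives the limit inequality $P_\theta\leq2\tau$.

Set $\delta:=\eta-b$ and $L(x):=1/x-\cot x$. Recall that $c=\sin b$ and $s=\cos b$. After dividing by $s^2$, the previous inequality becomes
\[
\la^2-1\geq\frac1{c^2\cos\eta}\Big(c\sin\delta-b\,\delta\,\frac{\sin\eta}\eta\Big)=\frac{b\,\delta\sin\delta}{c\cos\eta}\cdot\frac{L(b)+L(\delta)}{b+\delta},
\]
where the cases $b\,\delta\,\eta=0$ are understood as limits. The function $L$ is odd and $L'\geq1/3$ on $(-\pi,\pi)$, so that the last quotient is at least $1/3$. Moreover, $\delta\sin\delta\geq\sin^2\delta$ and $\sin\delta/\cos\eta=\rho/\la-c$. This gives the second inequality in \eqref{eq:gain}, and also $\la\geq1$.
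\end{proof}

\begin{proposition}
\label{prop:V}
Suppose that $\la\leq\Lambda$, where $1.25\leq\Lambda^2\leq2.5$. Then $V\leq CU$ for any constant
\[
C\geq\max\Big\{5.5,\ \frac{3.75}s,\ G,\ \frac{(1.5\,r\Lambda^3-c)^2}{\Lambda^2-1}\Big\},\qquad
G:=\bigg(\sqrt{3.33\,\frac cb\,\sqrt{1+\Big(\frac{1.665\,r}{s}\Big)^2}}+0.162\,c\bigg)^2.
\]
\end{proposition}

\begin{proof}
Let $u:=\la^2-1$ and $\sigma:=\rho/\la-c$, so that $\rho-c=\la\sigma+(\la-1)c$. We check that $|\rho-c|\leq\sqrt{Cu}$ almost everywhere.

Suppose that $\rho\geq c$. If $u\leq0.11$, then $\tan\eta\leq\tau^2/a\leq1.665\,r/s$ and $\la-1\leq0.162\sqrt u$. Hence $\rho-c\leq\sqrt{Gu}$ by \eqref{eq:gain}. If $u\geq0.11$ we use that $\rho-c\leq1.5\,r\la^3-c$. This bound is convex in $u$, whereas $\sqrt{Cu}$ is concave, so it suffices to compare them at the endpoints. At $\la=\Lambda$ the comparison holds by the choice of $C$. At $u=0.11$ the bound is at most $0.755<\sqrt{5.5\,u}$, by \eqref{eq:r}.

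Suppose that $\rho<c$. Then $\eta<b$ and $|\rho-c|\leq\la|\sigma|$. If $u\leq0.25$ we have $\tan\eta\geq-2.5/\pi$, and so $1/\cos\eta\leq\max\{1/s,1.28\}$. Thus $(\rho-c)^2\leq\max\{3.75/s,4.8\}\,u$. If $u\geq0.25$ we use that $c-\rho\leq c+(2/\pi)(1-c^2)\la^3$. This is at most $1.171$ for $u=0.25$, and at most $2.62$ for $u=1.5$. Both values are less than $\sqrt{5.5\,u}$, and we conclude again by convexity.
\end{proof}

\section{Integral formulas and consequences}
\label{sec:formulas}

In this section we apply \eqref{eq:flux} to three kinds of functions $f$. Characteristic functions of half-planes bound $U$ in terms of $Y$, linear functions give a priori estimates, and complex powers control the low frequencies of $h$.

\begin{proposition}
\label{prop:UY}
We have $s^2U\leq Y$. Moreover, suppose that $\theta<\pi/2$ and that, with origin $o$, we have $h>0$ and $c|h'|\leq\nu h$ for some $\nu<1/s$. Then
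\[
U\leq\Big(1+\frac{c^2\nu^2}{1-s^2\nu^2}\Big)\,Y .
\]
\end{proposition}

\begin{proof}
Take $o$ as the origin. By \eqref{eq:area},
\begin{equation}
\label{eq:h2}
\av{h^2}=c^2+Y-s^2U .
\end{equation}
This proves the claim for $\theta=\pi/2$. Suppose that $\theta<\pi/2$. Fix $\psi$, and let $N(\var)\in[0,a]$ be the area of $\Om_\var\cap\{\operatorname{Im}(xe^{-i\psi})>0\}$. For $\var=\psi-\chi$ with $|\chi|<\pi/2$, the point $e^{i\var}(Z+it)$ lies in this half-plane when $t>h\tan\chi-h'$. So \eqref{eq:flux} gives $N'=\frac12\big(\tau^2-(h\tan\chi-h')^2\big)_+$. Integrating in $\chi$ and averaging in $\psi$, we obtain
\begin{equation}
\label{eq:ray}
a\geq\Big\langle\int_{-\pi/2}^{\pi/2}\frac12\big(\tau^2-(h\tan\chi-h')^2\big)_+\,d\chi\Big\rangle .
\end{equation}

For each $\var$ we keep only an interval $|\chi-\chi_0|<\theta$, where $\tan\chi_0=x\cot\theta$ and $|x|<1$. A direct integration yields
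\[
\int_{\chi_0-\theta}^{\chi_0+\theta}\frac12\,(h\tan\chi-h')^2\,d\chi=(\tan\theta-\theta)\,h^2+\theta h'^2+\frac{h^2x^2}{sc\,(1-x^2)}-2hh'\operatorname{artanh}x .
\]
The right side is at most $(\tan\theta-\theta)h^2+Bh'^2$ in two situations. The first one is $x=0$, with $B=\theta$. The second one is $x=sc\,h'/h$, with $B=a+sc\,s^2\nu^2/(1-s^2\nu^2)$, where we use that $|\operatorname{artanh}x|\geq|x|$ and $|x|\leq s\nu$. In both cases \eqref{eq:ray} implies
\[
a\geq\theta s^2(1+U)-(\tan\theta-\theta)\av{h^2}-BY .
\]
By \eqref{eq:h2}, this is $s^2U\tan\theta\leq(\tan\theta-\theta+B)\,Y$. Since $\tan\theta-\theta+a=s^2\tan\theta$, the two values of $B$ give the two inequalities.
\end{proof}

\begin{proposition}
\label{prop:apriori}
There is a point $o_1$ such that $h\geq c-\eps$ when $o_1$ is the origin. If $c\geq0.4$, then $\Om$ is contained in a disk of radius $R_1$ centered at $o_1$, and the following bounds hold, where $h'$ is computed with origin $o_1$.
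\[
\begin{array}{c|cccc}
 & U\leq & R_1\leq & |o-o_1|\leq & |h'|+\tau\leq\\ \hline
c\geq0.4 & 0.048\,q & 1+0.52\,q & 0.31\,q & \sqrt{1.9}\;s\\
c\geq0.9 & 0.0167\,s^2 & 1+0.393\,q & 0.287\,q & 1.212\,s
\end{array}
\]
\end{proposition}

\begin{proof}
Let $\Gamma(\var)$ be the centroid of $\Om_\var$ and $H:=\operatorname{Re}(\Gamma e^{-i\var})$. Formula \eqref{eq:flux} with $f(x)=x$ gives $\Gamma'=ir\la^3e^{i\var}$, and so $H+H''=r\la^3$. Let $o_1$ be the origin for which $H_{\pm1}=0$. By \eqref{eq:kernel}, the function $g:=H-r$ satisfies
\[
0\leq g\leq1.82\,\av g,\qquad\av g=rW .
\]
By Lemma~\ref{lem:cap} the height $e:=H-h$ of the centroid lies in $[0,e_*]$. Writing $m:=r-e_*$, we get
\[
h=m+g+(e_*-e)\geq m\geq c-\eps .
\]
Since $h_1=-e_1$, we have $|o-o_1|=2|e_1|\leq2e_*/\pi$. Lemma~\ref{lem:cap} also shows that the support function of $\Om$ is at most $H+2e_*$.

Suppose now that $c\geq0.4$. Using that $\av{g\rho}=\av{h\,(g+g'')}$, we find
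\[
\av{h\rho}=m^2+2m\,rW+r\av{g\,(\la^3-1)}+\av{(e_*-e)(\rho+r\la^3-e_*)} .
\]
The last two terms are nonnegative. Indeed, $a\leq0.793$ and $r\geq0.646$, so that \eqref{eq:gain} gives
\[
\rho+r\la^3\geq r\Big(1-\frac{3a}{2(\pi-a)}\Big)\geq0.31>e_* .
\]
Hence \eqref{eq:area} implies
\begin{equation}
\label{eq:apriori}
s^2U+2m\,rW\leq c^2-m^2\leq\eps\,(2c-\eps).
\end{equation}
We have $W\geq3U/2$, and $s^2+3rm=3r^2+s^2/3\geq3c$ by \eqref{eq:r}. Therefore $U\leq2\eps/3$. From \eqref{eq:apriori} we also get $g\leq0.91\,\eps\,(2c-\eps)/(c-\eps)\leq1.93\,\eps$, because $\eps/c\leq0.1074$. Thus we can take $R_1=r+2e_*+1.93\,\eps$. Finally, the endpoints of the chord lie in $\overline\Om$, so that $(|h'|+\tau)^2\leq R_1^2-(c-\eps)^2$. The table follows from \eqref{eq:r}, \eqref{eq:eps}, \eqref{eq:epsval} and $s^2=q(2-q)$.
\end{proof}

\begin{proposition}
\label{prop:low}
For any origin we have
\begin{equation}
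\label{eq:k2}
3|h_2|\leq\av{(\la^3-1)\,|Z|}.
\end{equation}
Suppose that the origin is $o$ and that $\Om$ lies in the disk of radius $R\geq1$ centered at $o$. Then
\begin{equation}
\label{eq:k3}
8|h_0||h_3|\leq\frac V{18}+\frac{R^3}{\sqrt2\,s}\,U ,
\end{equation}
and, for any $k\geq2$ with $k\theta\leq\sqrt6$,
\begin{equation}
\label{eq:kk}
(k^2-1)\Big(1-\frac{k^2\theta^2}{10}\Big)|h_k|\leq R^{k-1}\Big(W+\frac{(k-1)(k-2)}2\,\av{|Z-c|^2}\Big).
\end{equation}
\end{proposition}

\begin{proof}
Define $J_k(z,\tau):=\int_{-\tau}^\tau t\,(z+it)^k\,dt$. By integrating \eqref{eq:flux} over a period with $f(x)=x^k$, we get
\begin{equation}
\label{eq:closure}
\av{e^{ik\var}J_k(Z,\tau)}=0 .
\end{equation}
Note also that $\av{e^{ik\var}Z}=(1+k)h_{-k}$ for every integer $k$. For $k=2$, equation \eqref{eq:closure} is $\av{e^{2i\var}\la^3Z}=0$, which gives \eqref{eq:k2}.

For $k=3$ it is $\av{e^{3i\var}(\la^3Z^2-s^2\la^5/5)}=0$. Since $|Z|^2\leq R^2-s^2\la^2$, we have
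\[
\Big|(\la^3-1)Z^2-\frac{s^2}5(\la^5-1)\Big|\leq\int_1^{\la^2}\sqrt y\,\Big(\frac32R^2-s^2y\Big)\,dy\leq\frac{R^3}{\sqrt2\,s}\,(\la^2-1).
\]
On the other hand, as $h_{\pm1}=0$, multiplying the Fourier series gives
\[
\big|\av{e^{3i\var}Z^2}-8h_0h_{-3}\big|\leq2\sum_{j\geq2}\frac{|\rho_j||\rho_{j+3}|}{(j+1)(j+2)}\leq\Big(\frac1{12}+\frac1{42}\Big)\sum_{j\geq2}|\rho_j|^2\leq\frac V{18}.
\]
This proves \eqref{eq:k3}.

For general $k$ we pair $t$ with $-t$ in the integrals. All the points involved lie in the disk of radius $R$, since $|c+it|\leq1$ for $|t|\leq s$. So, for $z$ in the segment between $c$ and $Z$, we get
\[
|J_k(Z,\tau)-J_k(Z,s)|\leq\frac23\,s^3kR^{k-1}(\la^3-1),\qquad|\ptl_z^2J_k(z,s)|\leq\frac23\,s^3k(k-1)(k-2)R^{k-1}.
\]
An integration shows that $\ptl_zJ_k(c,s)=2i(k-1)\int_0^\theta\sin k\chi\,\sin\chi\,d\chi$. From $\sin k\chi\geq k\chi(1-k^2\chi^2/6)$ and $\sin\chi\geq s\chi/\theta$ we infer that the last integral is at least $(ks^3/3)(1-k^2\theta^2/10)$. Now \eqref{eq:kk} follows from \eqref{eq:closure} and Taylor's formula for $J_k(\cdot\,,s)$ at $c$.
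\end{proof}

\section{Main results}
\label{sec:main}

\begin{theorem}
\label{th:main}
Let $\Om\subset\rr^2$ be a bounded convex domain and $D$ a disk with $|D|=|\Om|$. Then
\[
I_\Om(v)\leq I_D(v)\quad\text{for any } v\in(0,|\Om|).
\]
If equality holds for some $v\in(0,|\Om|)$, then $\Om$ is a disk.
\end{theorem}

\begin{proof}
By scaling and by the symmetry of the profile, it suffices to prove that a domain satisfying \eqref{eq:H} for some $\theta\in(0,\pi/2]$ is a disk. We will show that $U=0$. Then $\tau=s$, and $\rho=c$ by \eqref{eq:gain}. So, with origin $o$, we have $h=c$ and $x_+=e^{i(\var+\theta)}$, which proves the claim.

If $\la\leq\Lambda$, convexity gives
\[
\la^3-1\leq\kappa_\Lambda(\la^2-1),\qquad\kappa_\Lambda:=\frac{\Lambda^3-1}{\Lambda^2-1}.
\]
On an interval $c\in[c_1,c_2]$ we bound the constant in Proposition~\ref{prop:V} by replacing $r$ with $r_+$, evaluating the decreasing factor $c/b$ at $c_1$, and evaluating everything else at $c_2$. We distinguish three cases.

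\smallskip
\emph{Case 1.} $c\leq0.4$.

The part of $\Om$ between the chords of directions $\var$ and $\var+\pi$ has area $\pi-2a$, and it contains the trapezoid spanned by them. Therefore
\[
h(\var)+h(\var+\pi)\leq w:=\frac{\pi-2a}{2s}=c+\frac bs\leq2.123\,c .
\]
Each cap has height at most $a/s$. Hence all the widths of $\Om$ are at most $w+2a/s$. As $b+sc\geq1.94\,c$ in this range, we deduce
\begin{equation}
\label{eq:case1a}
\la\leq\frac{\pi+2a}{4s^2}\leq\frac{\pi-1.94\,c}{2(1-c^2)} .
\end{equation}
Take $o_1$ as the origin. Then $c-\eps\leq h\leq w-c+\eps$, and the support function of $\Om$ is at most $w-c+\eps+a/s=\pi/(2s)-c+\eps$. Thus
\begin{equation}
\label{eq:case1b}
|h|\leq1.123\,c+\eps,\qquad|h'|\leq\Big(\frac\pi{2s}-s-c\Big)+\eps .
\end{equation}
The $\pi$-periodic part of $h$ takes values in $[c-\eps,w/2]$, so that $|h_2|\leq\omega/\pi$ for any $\omega\geq\eps+0.062\,c$. We multiply this bound by \eqref{eq:k2}, and we use \eqref{eq:wirt} with $\kappa=9/64$. If $|Z|\leq z$, then Propositions~\ref{prop:UY} and \ref{prop:V} give
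\[
s^2U\leq Y\leq\frac9{64}\,V+5.47\,|h_2|^2\leq T\,U,\qquad T:=\frac{9C}{64}+0.581\,\omega\,\kappa_\Lambda\,z .
\]
The right side of \eqref{eq:case1a} and the bracket in \eqref{eq:case1b} are convex in $c$, so they are bounded by their values at the endpoints of an interval. Together with \eqref{eq:epsval}, this yields the following admissible values.
\[
\begin{array}{c|ccccc|c|c}
c\in & \Lambda^2 & C & \omega & \kappa_\Lambda & z & T\leq & s^2\geq\\ \hline
{[0,\,0.2]} & 2.47 & 5.81 & 0.130 & 1.97 & 0.77 & 0.932 & 0.96\\
{[0.2,\,0.3]} & 2.06 & 5.5 & 0.090 & 1.85 & 0.65 & 0.837 & 0.91\\
{[0.3,\,0.4]} & 1.985 & 5.5 & 0.081 & 1.83 & 0.68 & 0.833 & 0.84
\end{array}
\]
In every row $T<s^2$, and so $U=0$.

\smallskip
\emph{Case 2.} $0.4\leq c\leq0.9$.

By Proposition~\ref{prop:apriori} we can take $\Lambda^2=1.9$, so that $\kappa_\Lambda\leq1.8$. With origin $o_1$ we have $|Z|^2\leq R_1^2-s^2\leq1$, and \eqref{eq:k2} gives $|h_2|\leq0.6\,U$. With origin $o$, Proposition~\ref{prop:apriori} and \eqref{eq:epsval} give
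\begin{equation}
\label{eq:case2}
R\leq1+0.83\,q,\qquad h_0\geq1-1.072\,q,\qquad h\geq1-1.382\,q,\qquad|h'|\leq0.3785\,s+0.31\,q .
\end{equation}
From \eqref{eq:k3} we obtain $|h_3|\leq\beta U$ for any
\[
\beta\geq\frac1{8(1-1.072\,q)}\Big(\frac C{18}+\frac{(1+0.83\,q)^3}{\sqrt2\,s}\Big).
\]
By Proposition~\ref{prop:UY} we have $U\leq\mu Y$, where $\mu$ is any upper bound either for $1/s^2$ or, when $s\nu<1$, for
\begin{equation}
\label{eq:mu}
1+\frac{c^2\nu^2}{1-s^2\nu^2},\qquad\nu:=\frac{1-q}{1-1.382\,q}\,(0.3785\,s+0.31\,q).
\end{equation}
Now we use \eqref{eq:wirt} with $\kappa=16/225$. If $U_0\geq0.048\,q$, then $U\leq U_0$ and
\[
U\leq\mu\Big(\frac{16}{225}\,V+6.72\,|h_2|^2+8.9\,|h_3|^2\Big)\leq T\,U,\qquad T:=\mu\Big(\frac{16\,C}{225}+(2.42+8.9\,\beta^2)\,U_0\Big).
\]
On an interval $[c_1,c_2]$, the quantities $q$, $\nu$ and $s\nu$ are largest at $c_1$, whereas $c$ and $1/s$ are largest at $c_2$. We get the following admissible values, where $\mu$ comes from $1/s^2$ in the first two rows and from \eqref{eq:mu} in the others.
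\[
\begin{array}{c|cccc|c}
c\in & C & U_0 & \beta & \mu & T\leq\\ \hline
{[0.4,\,0.45]} & 5.56 & 0.0288 & 1.05 & 1.254 & 0.94\\
{[0.45,\,0.5]} & 5.80 & 0.0264 & 0.87 & 1.334 & 0.88\\
{[0.5,\,0.6]} & 6.46 & 0.0240 & 0.78 & 1.406 & 0.92\\
{[0.6,\,0.75]} & 8.02 & 0.0192 & 0.66 & 1.234 & 0.86\\
{[0.75,\,0.85]} & 9.82 & 0.0120 & 0.50 & 1.109 & 0.84\\
{[0.85,\,0.9]} & 11.35 & 0.0072 & 0.44 & 1.058 & 0.89
\end{array}
\]
In every row $T<1$, and so $U=0$.

\smallskip
\emph{Case 3.} $c\geq0.9$.

Here $s\leq0.436$ and $c/b\leq0.804$. Since $s^2+(1.665\,r)^2\leq1.665^2$ by \eqref{eq:r}, we have $G\leq5/s$. So, Proposition~\ref{prop:V} with $\Lambda^2=1.9$ gives $V\leq5U/s$. The bounds \eqref{eq:case2} still hold, and \eqref{eq:mu} is less than $1.05$. Together with the second row in Proposition~\ref{prop:apriori}, this shows that
\begin{equation}
\label{eq:case3}
U\leq1.05\,Y,\qquad W\leq1.89\,Y,\qquad U\leq0.0167\,s^2,\qquad Y\leq0.045\,s^2,\qquad R\leq1+0.68\,q .
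\end{equation}
Take $o$ as the origin. From \eqref{eq:h2} we get $|h_0^2-c^2|\leq Y$, and so $(h_0-c)^2\leq0.01\,Y$. Therefore
\[
\av{|Z-c|^2}=(h_0-c)^2+2\sum_{k\geq2}(1+k^2)|h_k|^2\leq1.26\,Y .
\]

Define $n>0$ by $n^2=2+8/s$, so that $n\geq4.5$ and $n^2\leq8.872/s$. For $2\leq k\leq n$ we have
\[
k^2\theta^2\leq4.15,\qquad R^{k-1}\leq e^{0.68\,q\,(n-1)}\leq1.27 .
\]
Moreover, $1.89+0.63\,(k-1)(k-2)\leq0.63\,(k^2-1)$. Hence \eqref{eq:kk} yields
\[
|h_k|\leq\frac{0.63\cdot1.27}{0.585}\,Y\leq1.37\,Y\qquad\text{for } 2\leq k\leq n .
\]
We apply \eqref{eq:wirt} with $\kappa=s/8$. Observe that $k^2-\kappa(k^2-1)^2\leq\kappa\,k^2(n^2-k^2)$. As the function $k^2(n^2-k^2)$ is unimodal on $[0,n]$, its sum over the integers $k\leq n$ is at most $2n^5/15+n^4/4\leq0.19\,n^5$. It follows that
\[
Y\leq\frac58\,U+A\,Y^2,\qquad A:=21\,s^{-3/2}.
\]
By \eqref{eq:case3}, the number $y:=AY$ satisfies $y\leq0.63$ and $y-y^2\leq5AU/8\leq0.145$. This forces $y\leq0.18$. Thus $0.82\,Y\leq5U/8\leq0.66\,Y$, which implies $Y=0$ and $U=0$. This completes the proof.
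\end{proof}

\begin{remark}
\label{re:polya}
For one half of the area, most of the argument is unnecessary. In this case $h(\var+\pi)=-h(\var)$, so that $h$ only has odd frequencies, and \eqref{eq:area} gives
\[
U=2\sum_{k\geq3}(k^2-1)|h_k|^2\leq\frac V8 .
\]
On the other hand $\la\leq\pi/2$ by \eqref{eq:case1a}, and Proposition~\ref{prop:V} gives $V\leq5.5\,U$. Hence $U=0$. This is a new proof of the solution of P\'olya's problem in \cite{efknt}.
\end{remark}

\begin{remark}
Let $K$ be an ellipse centered at $0$. A linear change of variables in Theorem~\ref{th:main} shows that, among convex domains of given area, the anisotropic profile $I_{\Om,K}(v)$ is largest exactly when $\Om$ is homothetic to $K$. We do not know the maximizers for other anisotropies.
\end{remark}

\appendix
\section{The centroid of a circular segment}
\label{app:r}

Here we prove \eqref{eq:r}. For $\gamma\in\{1/60,1/40\}$ let $Q:=1-3q/5+\gamma q^2$ and $F(\theta):=a-2s^3/(3Q)$. Then $r\geq Q$ if and only if $F\leq0$. We have $F(0)=0$, and from $a'=2s^2$ and $q'=s$ we obtain
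\[
F'(\theta)=\frac{2s^2q^2}{Q^2}\Big(\frac{7\gamma}3-\frac1{25}-\frac{13\gamma}{15}\,q+\gamma^2q^2\Big).
\]
For $\gamma=1/60$ the bracket is negative on $[0,1]$, so that $F\leq0$. For $\gamma=1/40$ it is decreasing, and it changes sign once. Thus $F$ first increases and then decreases. Since $F(\pi/2)=\pi/2-80/51>0$, we conclude that $F\geq0$.

\end{document}
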